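\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\bbox}{\hfill$\blacksquare$\bigbreak}
\newcommand{\step}[2]{\par\medskip\noindent(#1) {\em #2}\par\medskip\noindent}
\newcommand{\In}{\operatorname{in}}
\newcommand{\Out}{\operatorname{out}}

\title{Disjoint paths in tournaments and in digraphs of bounded stability number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chudnovsky, Scott and Seymour showed that, for fixed $k$, one can decide in polynomial time whether $k$ given pairs of vertices of a semicomplete digraph can be joined by vertex-disjoint directed paths. Can the degree of the polynomial be made independent of $k$? And does the theorem extend to digraphs of bounded stability number? We show that both answers are yes. For semicomplete digraphs on $n$ vertices we give an algorithm with running time $2^{O(k^8)}n^{O(1)}$; and for all fixed $k,\alpha$ we give a polynomial-time algorithm for digraphs with stability number at most $\alpha$. The two improvements cannot be combined unless $\mathrm{FPT}=\mathrm{W}[1]$, because the problem is W[1]-hard for stability number two.
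\end{abstract}

\section{Introduction}

A {\em problem instance} $(G,s_1,t_1,\ldots,s_k,t_k)$ consists of a digraph $G$ and $2k$ distinct vertices, its {\em terminals}. A {\em linkage} for it is a sequence $L=(P_1,\ldots,P_k)$ of vertex-disjoint paths, where $P_i$ runs from $s_i$ to $t_i$; and the {\em $k$ vertex-disjoint paths problem} asks whether a linkage exists. The undirected version is tractable for each fixed $k$, by a theorem of Robertson and Seymour~\cite{RS}, but Fortune, Hopcroft and Wyllie~\cite{FHW} proved that the directed version is NP-complete already when $k=2$.

Our digraphs are finite, with no loops or parallel edges (a pair of opposite edges is allowed), and paths are directed. We write $n=|V(G)|$, and $G|X$ for the subdigraph induced on $X$. A set $X$ is {\em complete to} a set $Y$ if $xy$ is an edge for all $x\in X$ and $y\in Y$. A set is {\em stable} if it includes no edge, and the {\em stability number} is the largest size of a stable set. Digraphs with stability number one are {\em semicomplete}, and those among them with no opposite edges are {\em tournaments}. The following is known.
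\begin{itemize}
\item For semicomplete digraphs, Bang-Jensen and Thomassen~\cite{BT} solved the case $k=2$, and Chudnovsky, Scott and Seymour~\cite{CSS1} gave an algorithm with running time $n^{O(k^3)}$.
\item The latter authors~\cite{CSS2} later handled digraphs given with a partition into $h$ semicomplete digraphs, in time $n^{O((hk)^5)}$.
\item Gomes, Lopes and Sau~\cite{GLS} showed that this last problem is W[1]-hard with parameter $h+k$. They also proved NP-completeness for tournaments when $k$ is part of the input, replacing a flawed proof in~\cite{BT}.
\end{itemize}

Two questions remained. The first is whether the problem is fixed-parameter tractable for tournaments. This is so for edge-disjoint paths, by a theorem of Fomin and Pilipczuk~\cite{FP}, and for vertex congestion greater than $k/2$~\cite{GLS}; but both papers leave the vertex-disjoint case open. We prove:

\begin{thm}\label{fpt}
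The $k$ vertex-disjoint paths problem can be solved in time $2^{O(k^8)}n^{O(1)}$ if $G$ is semicomplete.
\end{thm}

The second question, raised in~\cite{CSS1,CSS2}, concerns bounded stability number. Fradkin and Seymour~\cite{FS} solved the edge-disjoint problem in this setting. The vertex-disjoint problem was open even for two paths and stability number two, and in~\cite{CSS2} it was suspected to be NP-complete. We prove:

\begin{thm}\label{stable}
For all fixed $k,\alpha\ge1$, the $k$ vertex-disjoint paths problem can be solved in polynomial time if $G$ has stability number at most $\alpha$.
\end{thm}

One would like a common strengthening of \ref{fpt} and \ref{stable}, but there is none unless $\mathrm{FPT}=\mathrm{W}[1]$. Indeed, the hardness theorem of~\cite{GLS} holds with $h=2$:

\begin{thm}\label{hard}
The $k$ vertex-disjoint paths problem is {\rm W[1]}-hard with parameter $k$, even if $G$ is given with a partition of $V(G)$ into two sets that induce tournaments.
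\end{thm}

We obtain \ref{stable} from a more general result. As in~\cite{CSS1}, a path is {\em minimal} if no edge of $G$ goes from one of its vertices to a later vertex other than the next. Say $G$ is {\em $(d,\alpha)$-dominant} if for every minimal path $P$ with $d$ vertices, and every stable set $S$ of $\alpha$ vertices outside $P$, there is an edge (in some direction) between $S$ and $V(P)$. With $d=1$ this says that the stability number is at most $\alpha$, and with $\alpha=1$ it defines the $d$-path-dominant digraphs of~\cite{CSS1}.

Again following~\cite{CSS1}, a linkage $(P_1,\ldots,P_k)$ is an {\em $x$-linkage}, where $x=(|V(P_1)|,\ldots,|V(P_k)|)$, and $x$ is called a {\em quality} of the instance. The qualities that are minimal in the coordinatewise order are {\em key}.

\begin{thm}\label{key}
For all $d,\alpha,k\ge1$ there is an algorithm with the following specification.
\begin{itemize}
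\item {\bf Input:} A problem instance $(G,s_1,t_1,\ldots,s_k,t_k)$ with $G$ $(d,\alpha)$-dominant.
\item {\bf Output:} All its key qualities.
\item {\bf Running time:} $O(n^C)$, where $C$ is a computable function of $d,\alpha,k$.
\end{itemize}
\end{thm}

The case $\alpha=1$ is the main theorem of~\cite{CSS1}; control of the individual path lengths was not obtained in~\cite{CSS2}. Our exponent $C$ is enormous, however, and \ref{key} does not improve the running times of those papers where they apply.

Here is an outline. For \ref{fpt} we follow the pattern of~\cite{RS,FP}: either the digraph has a decomposition suitable for dynamic programming, or some vertex can be deleted without changing the answer. An example in~\cite{FP} shows that directed pathwidth is the wrong measure for this purpose. Our decomposition instead allows arbitrarily many edges to jump over the piece being decomposed. For \ref{key} we show, as was done in~\cite{CSS1,CSS2} for smaller classes, that the vertices of an optimal linkage have a good enumeration. In those papers the enumeration is built greedily; ours comes from a topological order of an auxiliary acyclic digraph. The two proofs are independent.

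\section{An irrelevant vertex}

We begin with a sufficient condition for a linkage. Results of this kind go back to Thomassen~\cite{Th}; we include a proof of the form we need.

\begin{thm}\label{link}
Let $a_1,b_1,\ldots,a_k,b_k$ be distinct vertices of a semicomplete digraph, and let $U$ be a set of other vertices. Suppose that for every $i$, and every $Y\subseteq U$ with $|Y|<k^2$, there is a path from $a_i$ to $b_i$ with interior in $U\setminus Y$. Then there are vertex-disjoint paths from $a_i$ to $b_i$ $(1\le i\le k)$ with interiors in $U$.
\end{thm}
\Proof
We use induction on $k$, and may assume $k\ge2$. If some pair is joined by a path with at most three edges and interior in $U$, delete this path and apply the inductive hypothesis; this is possible since $(k-1)^2+2\le k^2$. So we assume there is no such path.

Take the subdigraph induced on $U$, and add $k$ copies of each $a_i$, with their edges to $U$, and $k$ copies of each $b_i$, with their edges from $U$. Any set of fewer than $k^2$ vertices misses a copy of $a_i$ and a copy of $b_i$ for some $i$, and so misses a path between these copies. By Menger's theorem there are $k^2$ paths with disjoint nonempty interiors in $U$, such that $k$ of them start at each $a_i$ and $k$ end at each $b_j$. A regular bipartite multigraph is a union of perfect matchings, so these paths can be partitioned into sets $\mathcal M_1,\ldots,\mathcal M_k$, each containing one path from each $a_i$ and one path to each $b_j$.

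Suppose that one of the paths ends with the edge $yb_j$, and another starts with $a_jx$. Then $xy$ is not an edge, since $a_j,x,y,b_j$ would form a path with three edges; so $yx$ is an edge. Now $\mathcal M_i$ defines a permutation of $\{1,\ldots,k\}$. Following its cycle through $i$, and passing from each path to the next by an edge $yx$ as above, we obtain a path from $a_i$ to $b_i$ whose interior lies in the interiors of members of $\mathcal M_i$. These $k$ paths are disjoint. This proves \ref{link}.\bbox

In the rest of this section and in the next, $(G,s_1,t_1,\ldots,s_k,t_k)$ is a problem instance with $G$ semicomplete, and
$$p=k^2+2k,\qquad w=6p^2,\qquad \ell=2(w+p)+2k.$$
A {\em frame} is a set $W\subseteq V(G)$, together with a partition of $V(G)\setminus W$ into sets called {\em left layers} and {\em right layers}, such that
\begin{itemize}
\item for each left layer, fewer than $p$ vertices of $W$ have an in-neighbour in it; and
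\item for each right layer, fewer than $p$ vertices of $W$ have an out-neighbour in it.
\end{itemize}
For $v\in W$, let $\lambda(v)$ be the number of left layers that contain an in-neighbour of $v$, or $p$ if this number exceeds $p$. Define $\rho(v)$ in the same way from right layers and out-neighbours. For $X\subseteq W$, let $\lambda(X)$ and $\rho(X)$ be the corresponding sums. The {\em boundary} of the frame is the set of $v\in W$ such that $v$ is a terminal or $\lambda(v)+\rho(v)>0$.

A {\em separation} is a partition $(A,C,B)$ of $W$ with $A,B\neq\emptyset$ and $|C|<p$, such that there is no edge from $A$ to $B$. It is {\em good} if
\begin{itemize}
\item $\lambda(W)<w$ or $\lambda(A)\ge p$; and
\item $\rho(W)<w$ or $\rho(B)\ge p$.
\end{itemize}

\begin{thm}\label{irrelevant}
Suppose that a frame with $|W|>\ell$ has no good separation, and let $z\in W$ not belong to its boundary. If the instance has a linkage, then it has one that avoids $z$.
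\end{thm}
\Proof
Let $(P_1,\ldots,P_k)$ be a linkage. Initially, let $Z$ consist of $z$ and the first and last vertices in $W$ of each $P_i$ that meets $W$. For $i=1,\ldots,k$ in turn, do the following.
\begin{itemize}
\item Let $x_i$ be the first vertex of $P_i$ that is in $W$ or has an out-neighbour in $W\setminus Z$, if there is one. If $x_i\in W$, put $a_i=x_i$. Otherwise let $a_i$ be an out-neighbour of $x_i$ in $W\setminus Z$, and add it to $Z$.
\item Let $y_i$ be the last vertex of $P_i$ that is in $W$ or has an in-neighbour in $W\setminus Z$, if there is one. If $y_i\in W$, put $b_i=y_i$. Otherwise let $b_i$ be an in-neighbour of $y_i$ in $W\setminus Z$, and add it to $Z$.
\end{itemize}
From now on $Z$ denotes the final set. Thus $|Z|\le 4k+1$ and $|W\setminus Z|\ge p$. Since $G$ is semicomplete, every vertex of a left layer has an in-neighbour in $W\setminus Z$, and every vertex of a right layer has an out-neighbour in $W\setminus Z$.

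Say $i$ is {\em active} if $x_i,y_i$ exist and $x_i$ is not later than $y_i$ in $P_i$. If $P_i$ meets $W$ then $i$ is active. For active $i$, we {\em keep} the subpaths of $P_i$ from $s_i$ to $x_i$ and from $y_i$ to $t_i$; for inactive $i$ we keep all of $P_i$.

\step{1}{The sets $\{a_i,b_i\}$, for $i$ active, are pairwise disjoint, do not contain $z$, and cover the kept vertices in $W$. At most $2k$ kept vertices outside $W$ have both an in-neighbour and an out-neighbour in $W\setminus Z$.}
Disjointness and covering are immediate from the construction. If $a_i=z$, then $z=x_i$ is the first vertex of $P_i$ in $W$. It is not a terminal, and $\lambda(z)=0$, so its predecessor in $P_i$ lies in a right layer. This predecessor has an out-neighbour in $W\setminus Z$, contrary to the choice of $x_i$. Likewise $b_i\ne z$. Finally, a kept vertex of $P_i$ different from $x_i,y_i$ has no out-neighbour in $W\setminus Z$ if it precedes $x_i$ or $x_i$ does not exist, and has no in-neighbour there if it follows $y_i$ or $y_i$ does not exist; and one of these cases applies. So (1) holds.

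\medskip
Let $U$ be the set of vertices that are not kept and are different from $z$ and from all $a_i,b_i$ with $i$ active.

\step{2}{If $i$ is active, $a_i\neq b_i$, and $Y\subseteq U$ with $|Y|<k^2$, then there is a path from $a_i$ to $b_i$ with interior in $U\setminus Y$.}
Suppose not. Let $C=W\setminus((U\setminus Y)\cup\{a_i,b_i\})$; by (1), $|C|<k^2+2k=p$. Let $A$ be the set of vertices of $W$ reachable from $a_i$ in $G|((U\setminus Y)\cup\{a_i\})$, and let $B=W\setminus(A\cup C)$, so $b_i\in B$. Then $(A,C,B)$ is a separation, and no vertex of $U\setminus Y$ has both an in-neighbour in $A$ and an out-neighbour in $B$. The separation is not good. The rest of the argument is symmetric under reversing all edges, so we may assume that $\lambda(W)\ge w$ and $\lambda(A)<p$.

Form a bipartite graph by joining each $v\in W$ to $\lambda(v)$ left layers that contain in-neighbours of $v$. It has at least $w$ edges and maximum degree at most $p$, so by K\H{o}nig's theorem it has a matching of size $6p$. Thus there are edges $u_jv_j$ $(1\le j\le 6p)$ of $G$, where the $u_j$ are in distinct left layers and the $v_j$ are distinct vertices of $W$.

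Each of the following holds for fewer than $p$ values of $j$: $v_j\in A$ (as $\lambda(A)<p$); $v_j\in C$; $u_ja_i$ is an edge (as $\lambda(a_i)<p$). Discard these values. Discard also those with $u_j\in Y$, those with $v_j\in Z$, and those for which $u_j$ is one of the at most $2k$ exceptional vertices of (1). Since $3p+k^2+(4k+1)+2k<6p$, some $j$ remains. Then $u_j$ has an in-neighbour in $W\setminus Z$, and the out-neighbour $v_j\in W\setminus Z$. So $u_j$ is not kept, and $u_j\in U\setminus Y$. But $a_iu_j$ is an edge and $v_j\in B$, a contradiction. So (2) holds.

\medskip
By (2) and \ref{link}, there are disjoint paths $R_i$ from $a_i$ to $b_i$, for $i$ active, with interiors in $U$ (if $a_i=b_i$, then $R_i$ has one vertex). For active $i$, the vertices of $R_i$ and the kept vertices of $P_i$ include a path from $s_i$ to $t_i$. These paths, with the $P_i$ for inactive $i$, form a linkage avoiding $z$. This proves \ref{irrelevant}.\bbox

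\section{The algorithm for semicomplete digraphs}

Let $(A,C,B)$ be a good separation of a frame. If a vertex of $C$ has no in-neighbour in $A$ we can move it to $B$, and if it has no out-neighbour in $B$ we can move it to $A$; the separation stays good. So we always assume that every vertex of $C$ has an in-neighbour in $A$ and an out-neighbour in $B$. We define two frames, the {\em children} of the given one:
\begin{itemize}
\item $A\cup C$, with the old layers and the new right layer $B$; and
\item $B\cup C$, with the old layers and the new left layer $A$.
\end{itemize}
The boundary of a child includes $C$, and contains all boundary vertices of the parent that lie in the child. Say a frame is {\em light} if $\lambda(W),\rho(W)\le w+p$. The boundary of a light frame has at most $\ell$ vertices.

\begin{thm}\label{decomp}
In time $2^{O(k^4)}n^{O(1)}$ we can find either
\begin{itemize}
\item a non-terminal vertex whose deletion does not affect whether a linkage exists; or
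\item a rooted binary tree of light frames, with at most $n$ leaves, in which the root has $W=V(G)$, each leaf has $|W|\le\ell$, and the children of every other frame arise from a good separation as above.
\end{itemize}
\end{thm}
\Proof
Start with the frame $V(G)$, with no layers, and split frames with $|W|>\ell$ along good separations for as long as possible. The children of a light frame are light. For instance, in the child $B\cup C$ the values of $\rho$ are unchanged, while the total of $\lambda$ is at most $\lambda(W)-\lambda(A)+|C|$; and this is at most $w+p$ since the separation is good. If we meet a frame with $|W|>\ell$ and no good separation, then it has a vertex outside its boundary, and by \ref{irrelevant} the first outcome holds.

When a frame is split, the sum of $\max(1,|W|-p)$ over the leaves does not increase, since $A,B\ne\emptyset$ and $|C|<p$. So there are never more than $n$ leaves.

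It remains to search for a good separation. Let $S$ range over the singleton subsets of $W$ if $\lambda(W)<w$, and over the subsets of the boundary with $\lambda(S)\ge p$ otherwise. Let $T$ range similarly, using $\rho$. There are at most $(n+2^\ell)^2$ pairs $(S,T)$. A good separation exists if and only if there is a separation with $S\subseteq A$ and $T\subseteq B$ for one of these pairs, and this is a maximum flow problem. Since $\ell=O(k^4)$, this proves \ref{decomp}.\bbox

\noindent{\bf Proof of \ref{fpt}.}\ \
Apply \ref{decomp}. If the first outcome holds, delete the vertex and start again. After at most $n$ repetitions we have a tree as in the second outcome.

A linkage exists if and only if $V(G)$ can be coloured with $1,\ldots,k$ so that, for each $i$, there is a path from $s_i$ to $t_i$ all of whose vertices have colour $i$. The {\em classes} of a frame are the singleton subsets of its boundary, and the set of all other vertices of $W$. The {\em signature} of a colouring of $W$ consists of its restriction to the boundary, and the set of triples $(i,X,Y)$, with $X,Y$ classes, such that $G|W$ has a path of colour $i$ from a vertex of $X$ to a vertex of $Y$. Unless $X,Y$ are both the non-boundary class, $i$ is determined by the colouring of the boundary. So there are $2^{O(\ell^2)}$ possible signatures.

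We compute the set of signatures of each frame, starting at the leaves, where we try all colourings. Suppose a frame is split along $(A,C,B)$. A colouring of $W$ is a pair of colourings of the children that agree on $C$; agreement can be read from their signatures, and we claim that these determine the signature for $W$.

Every class of a child is included in a class of the parent, and in one of $A,B,C$; and the vertices of $C$ form singleton classes in both children. Say a sequence $(i,X_1,Y_1),\ldots,(i,X_r,Y_r)$ of triples from the two signatures is a {\em chain} if for each $j<r$, either $Y_j=X_{j+1}\subseteq C$, or $Y_j\subseteq B$ and $X_{j+1}\subseteq A$. Every edge of $G|W$ lies in a child or goes from $B$ to $A$, so every path of colour $i$ gives a chain. Conversely, $B$ is complete to $A$, so every chain gives a walk of colour $i$ from $X_1$ to $Y_r$. The claim follows, and the new signature can be computed in polynomial time.

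Thus each frame takes time $2^{O(\ell^2)}n^{O(1)}$. There is a linkage if and only if some signature of the root contains $(i,\{s_i\},\{t_i\})$ for every $i$. This proves \ref{fpt}.\bbox

\section{Gates and an enumeration}

We turn to \ref{key}. Throughout this section, $G$ is $(d,\alpha)$-dominant, $x$ is a key quality, and $L=(P_1,\ldots,P_k)$ is an $x$-linkage, with vertex set $V(L)$. Each $P_i$ is a minimal path, because $x$ is key. All constants, and the words ``bounded'' and ``sufficiently large'', depend only on $d,\alpha,k$ and any parameters named, and do so computably.

A {\em gate of size $q$} is a set $g$ of $q$ disjoint subpaths of the same $P_i$, called its {\em strands}, each with at most $d+1$ vertices. Let $\In(g)$ and $\Out(g)$ be the sets of first and last vertices of the strands. We write $g\to g'$ if $\Out(g)$ is complete to $\In(g')$. A subset of $V(P_i)$ is regarded as a gate with one-vertex strands. The first lemma is a variant of the cyclic rerouting arguments of~\cite{CSS1,CSS2}, and its thinning step is taken from~\cite{CSS2}.

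\begin{thm}\label{short}
For every $p\ge1$ there exists $q$ such that there are no gates $g_1,\ldots,g_r$ of size $q$, with $1\le r\le p$ and $g_1\to g_2\to\cdots\to g_r\to g_1$.
\end{thm}
\Proof
Let $m=k+2+p(d+1)$ and $q=pm$, and suppose such gates exist. First we thin them. Scan $P_i$ from its first vertex, and stop as soon as $m$ whole strands of one gate have been passed. Retain just these strands of that gate, and discard from the unprocessed gates all strands that meet the scanned part; each loses at most $m$. Then resume the scan for the unprocessed gates. In this way each $g_j$ is reduced to $m$ strands, and the resulting gates occupy pairwise disjoint subpaths of members of $L$. Call a strand {\em spare} if it is neither first nor last in its gate.

Suppose $P_i$ contains a gate. Let its first and last strands be $S_i\in g_a$ and $T_i\in g_b$. Replace the part of $P_i$ strictly between $S_i$ and $T_i$ by a sequence of spare strands, one from each of $g_{a+1},\ldots,g_{b-1}$ in turn. (Subscripts are modulo $r$; if $a=b$ we use all the other gates.) The edges needed to join them are present. All spare strands lie in the parts being replaced, and each gate has at least $k$ of them, so we can do this for all such $i$ with disjoint strands, and obtain a linkage. Each altered path loses at least $m-2$ vertices and gains at most $p(d+1)<m-2$. This contradicts that $x$ is key, and proves \ref{short}.\bbox

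Say $X$ {\em $q$-feeds} $Y$ if there is a gate $g$ of size $q$, whose strands have at most $d$ vertices, such that $\In(g)\subseteq X$ and $\Out(g)$ is complete to some $q$ vertices of $Y$. We need a consequence of the K\H{o}v\'ari--S\'os--Tur\'an theorem~\cite{KST}: for all $q$ and $\varepsilon>0$, every bipartite graph with edge density at least $\varepsilon$ and both sides sufficiently large contains $K_{q,q}$.

\begin{thm}\label{feed}
For every $q\ge1$ there exists $N(q)\ge q$ with the following property. If $\mathcal X$ is a family of $N(q)$-element subsets of $V(P_i)$, then there are at most $\alpha$ members of $\mathcal X$ such that every member is $q$-fed by one of them. In particular, every set of at least $N(q)$ vertices of $P_i$ $q$-feeds itself.
\end{thm}
\Proof
Let $m$ be sufficiently large, let $N(q)=(\alpha+1)m$, and suppose the statement fails for $\mathcal X$. We choose $X_j\in\mathcal X$ and $B_j\subseteq X_j$ for $j=0,\ldots,\alpha$, while scanning $P_i$ backwards from its last vertex. Let $\mathcal X_j$ be the set of members not $q$-fed by any of $X_0,\ldots,X_{j-1}$; it is nonempty by assumption. Resume the scan, and stop as soon as $m$ new vertices of some $X_j\in\mathcal X_j$ have been passed; let $B_j$ be the set of these vertices. This is possible, because a member of $\mathcal X_j$ has at most $m$ vertices in each of the $j$ earlier stages. Thus, for $a<b$, the set $B_b$ entirely precedes $B_a$, and is not $q$-fed by $B_a$.

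Delete the last vertex from each of $B_1,\ldots,B_\alpha$, and choose $\lfloor m/d\rfloor$ disjoint $d$-vertex subpaths of $P_i$ with first vertices in $B_0$. Pick one of these subpaths $Q$, and vertices $v_j\in B_j$ $(1\le j\le\alpha)$, independently and uniformly at random. Since $G$ is $(d,\alpha)$-dominant, there is an edge between two of $Q,v_1,\ldots,v_\alpha$; and since $P_i$ is minimal, it is directed from the later one in $P_i$ to the earlier. So one of at most $d\alpha^2$ events occurs, each of the form ``there is an edge from the $h$th vertex of $Q$ to $v_b$'' or ``$v_av_b$ is an edge'' with $a<b$. One of them has probability at least $1/(d\alpha^2)$. The corresponding bipartite graph contains $K_{q,q}$, so some $B_a$ $q$-feeds some $B_b$ with $a<b$, a contradiction. This proves \ref{feed}.\bbox

Now we can remove the bound on the length of the cycle in \ref{short}.

\begin{thm}\label{acyclic}
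There is a constant $T$ such that the relation $\to$ on the gates of size $T$ is acyclic.
\end{thm}
\Proof
Let $q$ satisfy \ref{short} with $p=2k\alpha$, and let $T=N(q)$. Suppose that $g_1\to\cdots\to g_r\to g_1$, where these gates have size $T$; read subscripts modulo $r$. By \ref{feed}, applied in each $P_i$, there is a set $J$ of at most $k\alpha$ indices such that each set $\In(g_h)$ is $q$-fed by $\In(g_j)$ for some $j\in J$.

For each $j\in J$, choose $\pi(j)\in J$ such that $\In(g_{\pi(j)})$ $q$-feeds $\In(g_{j-1})$. Then there are gates $f_j,f_j'$ of size $q$ with
$$\In(f_j)\subseteq\In(g_{\pi(j)}),\qquad f_j'\subseteq g_{j-1},\qquad f_j\to f_j'.$$
If $\pi(h)=j$ then $f_j'\to f_h$, because $g_{j-1}\to g_j$. So a cycle of the map $\pi:J\to J$ yields a cyclic sequence of at most $2k\alpha$ gates of size $q$, contrary to \ref{short}. This proves \ref{acyclic}.\bbox

For $B\subseteq V(L)$, let $L|B$ be the set of maximal subpaths of members of $L$ with all vertices in $B$.

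\begin{thm}\label{order}
There is a constant $c$, and an enumeration of $V(L)$, such that for every initial segment $B$ of the enumeration,
\begin{itemize}
\item $L|B$ consists of at most $c$ paths; and
\item no set of $c$ vertices of $B$ is complete to a set of $c$ vertices of $V(L)\setminus B$.
\end{itemize}
\end{thm}
\Proof
By \ref{acyclic}, we can assign an integer $\tau(g)$ to each gate of size $T$ so that $g\to g'$ implies $\tau(g)>\tau(g')$. Let $T'=N(T)$ and $M=N(N(T')+d)+d$. Divide each $P_i$ into consecutive subpaths with $M$ vertices, called {\em blocks}, leaving fewer than $M$ vertices over at its end.

\step{1}{Each block $\beta$ includes sets $X_\beta,Z_\beta,Y_\beta$, of sizes $T',T,T'$ respectively, such that $X_\beta$ is complete to $Z_\beta$, and $Z_\beta$ is complete to $Y_\beta$.}
If $S$ is a set of $N(q)+d$ vertices of $\beta$, then some $q$ vertices of $\beta$ are complete to some $q$ vertices of $S$: apply \ref{feed} to $S$ without its last $d$ vertices, and note that the strands stay within $\beta$. Taking $S=V(\beta)$, we obtain two sets $S',Y'$ of size $N(T')+d$, with $S'$ complete to $Y'$. Taking $S=S'$, we obtain $T'$ vertices of $\beta$ complete to $T'$ vertices of $S'$. Passing to subsets gives (1).

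\medskip
Order the blocks so that $\tau(Z_\beta)$ is nondecreasing. Enumerate $V(L)$ by listing the leftover vertices first, and then the blocks in this order. Every initial segment differs in fewer than $(k+1)M$ vertices from the union of an initial segment of the blocks. So fix an initial segment of the blocks; call its members {\em past}, and the other blocks {\em future}. It suffices to show that the past blocks form a bounded number of subpaths, and that no sufficiently large set of vertices of past blocks is complete to a sufficiently large set of vertices of future blocks.

Choose $\theta$ such that $\tau(Z_\beta)\le\theta$ for past blocks and $\tau(Z_\beta)\ge\theta$ for future blocks. A subset $X$ of some $V(P_i)$ is {\em low} if $\Out(g)$ is complete to $X$ for some gate $g$ of size $T$ with $\tau(g)\le\theta$. It is {\em high} if it is complete to $\In(g)$ for some gate $g$ of size $T$ with $\tau(g)\ge\theta$. Subsets of low sets are low, and subsets of high sets are high. By (1), every past block includes a low set of size $T'$, and every future block includes a high set of size $T'$. If $g$ has size $T$, then $\tau(g)<\theta$ when $\In(g)$ is low, and $\tau(g)>\theta$ when $\Out(g)$ is high. In particular:

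\step{2}{No set of size $T$ is both low and high, and no low set of size $T$ is complete to a high set of size $T$.}
Next we show that lowness can be passed along a path.

\step{3}{Let $q\ge T$, and let $Y\subseteq V(P_i)\setminus\{t_i\}$ be a low set of size at least $N(q)$, whose members are pairwise at distance more than $d$ in $P_i$. Then the set $Y^+$ of their successors in $P_i$ includes a low set of size $q$.}
By \ref{feed}, there is a gate of size $q$, whose strands start in $Y^+$ and have at most $d$ vertices, and whose set of last vertices is complete to $q$ vertices of $Y^+$. Take $T$ of its strands, and extend each backwards by one vertex. They remain disjoint, and so form a gate $g$ with $\In(g)\subseteq Y$. Hence $\tau(g)<\theta$, and (3) follows.

\medskip
Say $v\in V(P_i)$ is {\em old} if some past block lies among $v$ and the (at most) $2M-1$ vertices immediately before it in $P_i$. Say $v$ is {\em young} if some future block lies among $v$ and the (at most) $2M-1$ vertices immediately after it.

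\step{4}{For every $q$, each sufficiently large set of old vertices of $P_i$ includes a low set of size $q$, and each sufficiently large set of young vertices of $P_i$ includes a high set of size $q$.}
The two statements are exchanged by reversing all edges and negating $\tau$, so we prove the first. Let $X$ be a set of old vertices. Passing to a subset, we may assume its members are pairwise at distance at least $2M$ in $P_i$. For each $v\in X$, choose a past block showing that $v$ is old, and a low set $Y_v$ of size $T'$ in this block.

By \ref{feed}, there are at most $\alpha$ of the sets $Y_v$ such that each $Y_v$ is $T$-fed by one of them. The gates $g$ that witness this have $\In(g)$ low, and so $\tau(g)<\theta$. There are at most $\alpha(dT')^T$ such gates, since a strand is determined by its first vertex and its length. Thus for each $v\in X$ there is one of these gates $g$, and an integer $j$ with $0\le j<2M$, such that $\Out(g)$ is complete to the vertex $j$ steps before $v$. At least $|X|/(2M\alpha(dT')^T)$ members of $X$ have the same $g$ and $j$, and the vertices $j$ steps before them form a low set. If $X$ is sufficiently large, $j$ applications of (3) now give a low subset of $X$ of size $q$. So (4) holds.

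\medskip
A sufficiently large set of vertices of $P_i$ that are both old and young would, by two applications of (4), include a set of size $T$ that is both low and high. So by (2), only boundedly many vertices are both old and young. Whenever a past block is immediately followed in $P_i$ by a future block, its last vertex is both old and young. Hence the past blocks form a bounded number of subpaths, and so do the future blocks.

A vertex of a past block is old unless its block is the first in one of these subpaths. So all but boundedly many vertices of past blocks are old; and similarly all but boundedly many vertices of future blocks are young. If a sufficiently large set of the former kind were complete to a sufficiently large set of the latter kind, we could pass to a large set of old vertices on one path and a large set of young vertices on one path. Then (4) would contradict (2). This proves \ref{order}.\bbox

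\section{The algorithm for key qualities}

Let $c$ be as in \ref{order}. A set $Z\subseteq V(G)$ is {\em $b$-simple} if there are sets $U,X\subseteq V(G)$, each of size at most $b$, such that
$$Z=\bigl(U\cup\{v\in V(G): v\text{ has at least $c$ in-neighbours in }U\}\bigr)\setminus X.$$
For fixed $b$, the $b$-simple sets can be listed in polynomial time.

\begin{thm}\label{simple}
There is a constant $b$ such that, with $L$ as in the previous section, every initial segment $B$ of the enumeration in \ref{order} equals $Z\cap V(L)$ for some $b$-simple set $Z$.
\end{thm}
\Proof
For each $Q\in L|B$ we find a bounded set $U_Q\subseteq V(Q)$ such that every other vertex of $Q$ has at least $c$ in-neighbours in $U_Q$. We may assume $Q$ has more than $cd+1$ vertices. Start with its last $cd+1$ vertices, and divide the last $cd$ of these into $c$ paths with $d$ vertices. Scan the remaining vertices of $Q$ from last to first, and add a vertex to $U_Q$ if it has fewer than $c$ in-neighbours in the current set.

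Since $Q$ is minimal, an added vertex has no out-neighbour in the $c$ paths, and so there is one of them to which it is joined by no edge at all. Also, it has at most $c$ neighbours among the vertices added before it, so the added vertices can be partitioned into $c+1$ stable sets. Since $G$ is $(d,\alpha)$-dominant, at most $c(c+1)(\alpha-1)$ vertices are added.

Let $U$ be the union of the sets $U_Q$; it has bounded size. Let $X$ be the set of vertices of $V(L)\setminus B$ with at least $c$ in-neighbours in $U$. By \ref{order}, $|X|\le c\binom{|U|}{c}$. The sets $U,X$ define the required set $Z$. This proves \ref{simple}.\bbox

The algorithms of~\cite{CSS1,CSS2} need sets like these to be nested as $B$ grows, and ours need not be. We avoid the difficulty by breaking ties, so that the optimal linkage has a unique vertex set. A similar device is used in the container method of~\cite{ACPRT}.

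\bigskip
\noindent{\bf Proof of \ref{key}.}\ \
Give the vertices of $G$ the weights $2^1,\ldots,2^n$, so that distinct sets have distinct total weights. A {\em fragment} is a set $F$ of at most $c$ disjoint paths. Its {\em weight} is that of its vertex set $V(F)$, and its {\em shape} is the set of triples (first vertex, last vertex, number of vertices) of its members. An {\em extension} of $F$ is a fragment obtained from it by adding one new vertex and at most two edges incident with that vertex.

We maintain a table with a cell for each pair $(Z,\sigma)$, where $Z$ is a $b$-simple set and $\sigma$ is a possible shape. The cell is either empty or holds one fragment of shape $\sigma$ with vertex set included in $Z$. Initially each cell $(Z,\emptyset)$ holds the empty fragment, and the other cells are empty. The algorithm is as follows.
\begin{itemize}
\item Perform $n$ rounds. In a round, list all extensions $F'$ of the fragments currently held. For each such $F'$, of shape $\sigma$ say, and each $b$-simple $Z\supseteq V(F')$, put $F'$ in the cell $(Z,\sigma)$ if that cell is empty or holds a heavier fragment.
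\item List the tuples $x$ such that some cell holds a fragment of shape $\{(s_i,t_i,x_i):1\le i\le k\}$, and output the minimal ones.
\end{itemize}
The table has polynomial size, so the running time is polynomial. Every tuple listed is a quality, so it is enough to show that every key quality $x$ is listed.

Let $L$ be an $x$-linkage of minimum weight, and let $v_1,\ldots,v_r$ be the enumeration of \ref{order}. For $0\le j\le r$, let $B_j=\{v_1,\ldots,v_j\}$, let $\sigma_j$ be the shape of $L|B_j$, and let $Z_j$ be a $b$-simple set with $Z_j\cap V(L)=B_j$.

\step{1}{If $F$ is a fragment of shape $\sigma_j$ with $V(F)\subseteq Z_j$, then either $V(F)=B_j$ or $V(F)$ is heavier than $B_j$.}
Since $F$ avoids $V(L)\setminus B_j$, we can replace each member of $L|B_j$ by the member of $F$ with the same ends, and obtain another $x$-linkage. So $V(F)$ is not lighter than $B_j$. Distinct sets have distinct weights, and (1) follows.

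\step{2}{From the end of round $j$ onwards, the cell $(Z_j,\sigma_j)$ holds a fragment with vertex set $B_j$.}
This is true for $j=0$. Let $j\ge1$, and let $F$ be the fragment in $(Z_{j-1},\sigma_{j-1})$ at the start of round $j$. By induction $V(F)=B_{j-1}$. Add to $F$ the vertex $v_j$ and the edges of $L$ between $v_j$ and $B_{j-1}$. As $F$ has the same shape as $L|B_{j-1}$, this gives an extension with shape $\sigma_j$ and vertex set $B_j$. It is offered to the cell $(Z_j,\sigma_j)$ in round $j$, and (2) follows from (1).

\medskip
Taking $j=r$ in (2) shows that $x$ is listed. This proves \ref{key}, and hence \ref{stable}.\bbox

\section{Two tournaments}

Finally we prove \ref{hard}. As in the reductions of Slivkins~\cite{Sl} and Gomes, Lopes and Sau~\cite{GLS}, some of the paths select vertices of a graph by leaving a gap in a long row, and the others use these gaps to check adjacency. The new point is that two tournaments suffice.

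\bigskip
\noindent{\bf Proof of \ref{hard}.}\ \
Let $H$ be a graph with vertex set $\{1,\ldots,m\}$, and let $r\ge1$. Deciding whether $H$ has a clique of size $r$ is W[1]-hard with parameter $r$~\cite{DF}. We construct, in polynomial time, an equivalent problem instance with $k=r^2+8r$.

A {\em selector} has four disjoint paths, its {\em tracks}, with vertices in the following orders:
\begin{align*}
U&:\ u_{-3},u_{-2},\ldots,u_{m+3}, & X&:\ x_0,C_1,x_1,C_2,\ldots,C_m,x_m,\\
V&:\ v_{-3},v_{-2},\ldots,v_{m+3}, & Y&:\ y_m,y_{m-1},\ldots,y_0.
\end{align*}
Here each $C_a$, called a {\em slot}, is a subpath with $r$ vertices. The selector also has the edges
$$u_ax_a,\qquad u_{a+1}y_{a-1},\qquad x_{a-1}v_{a-1},\qquad y_av_{a-2}\qquad(1\le a\le m),$$
and the four terminal pairs $(u_{-3},x_m)$, $(x_0,v_{m+3})$, $(u_{m+3},y_0)$, $(y_m,v_{-3})$.

Take $2r$ disjoint selectors $S_1,\ldots,S_r,S_1',\ldots,S_r'$. Order their tracks from top to bottom by listing the selectors in this order, and the tracks of each in the order $U,X,Y,V$. Let $K_1$ consist of the tracks $X,Y$ of the unprimed selectors and the tracks $U,V$ of the primed selectors, and let $K_2$ consist of the other tracks. Make each of $K_1,K_2$ a tournament, by adding all edges from each of its tracks to its lower tracks, and all edges from a vertex of a track to an earlier, nonconsecutive vertex of the same track.

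Make slot $C_a$ of $S_i$ complete to slot $C_b$ of $S_j'$ whenever $i=j$ and $a=b$, or $i\neq j$ and $ab\in E(H)$. So far, every edge between different tracks goes downwards.

For $1\le i,j\le r$, add a terminal pair $(p_{ij},q_{ij})$, with edges from $p_{ij}$ to all slot vertices of $S_i$, and from all slot vertices of $S_j'$ to $q_{ij}$. Add $p_{ij}$ to $K_2$, with an edge from every track vertex of $K_2$; add $q_{ij}$ to $K_1$, with an edge to every track vertex of $K_1$; and add an arbitrary tournament on the $p_{ij}$, and another on the $q_{ij}$. This completes the construction, and $K_1,K_2$ are tournaments partitioning the vertex set.

\step{1}{For each $a\in\{1,\ldots,m\}$, the four pairs of a selector can be linked within the selector, avoiding $C_a$.}
Use the paths
\begin{gather*}
u_{-3},\ldots,u_a,x_a,\ldots,x_m;\qquad x_0,\ldots,x_{a-1},v_{a-1},\ldots,v_{m+3};\\
u_{m+3},u_{a+1},y_{a-1},\ldots,y_0;\qquad y_m,\ldots,y_a,v_{a-2},v_{-3}.
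\end{gather*}

\step{2}{In every linkage, the four paths of a selector cover all vertices of its tracks $X,Y$, except for one slot.}
Call the paths $R_1,\ldots,R_4$, in the order of their pairs above. They contain no $p_{ij}$ or $q_{ij}$, so they only move downwards between tracks, and stay in the selector. Within a track, a path can advance only one vertex at a time. So a path that starts at the first vertex of a track uses an initial subpath of it, and a path that ends at the last vertex uses a final subpath.

Thus $R_1$ is $u_{-3},\ldots,u_a,x_a,\ldots,x_m$ for some $a$. The path $R_3$ leaves $U$ later than $u_a$, so it cannot enter $X$; hence it uses an edge $u_{b+1}y_{b-1}$ with $b\ge a$, and contains $y_{b-1},\ldots,y_0$. Therefore $R_4$ starts with $y_m,\ldots,y_e,v_{e-2}$ for some $e\ge b$. The path $R_2$ ends with $v_f,\ldots,v_{m+3}$, where $v_f$ is its first vertex in $V$; so $f>e-2$. It cannot reach $v_f$ from $Y$, since it would use $y_{f+2}$, which would belong to $R_4$. So it reaches $v_f$ from $x_f$, and $f<a$. Now $e-2<f<a\le b\le e$, and so $a=b=e=f+1$. Hence $Y$ is covered, and so is all of $X$ except $C_a$. So (2) holds.

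\medskip
Suppose $\{a_1,\ldots,a_r\}$ is a clique of $H$. By (1), link the pairs of $S_i$ and of $S_i'$ avoiding slot $C_{a_i}$. Join $p_{ij}$ to $q_{ij}$ through the $j$th vertex of the free slot of $S_i$ and the $i$th vertex of the free slot of $S_j'$. This is a linkage.

Conversely, take a linkage, and let $C_{a_i}$ and $C_{b_i}$ be the slots of $S_i$ and $S_i'$ left free in (2). The path $R_{ij}$ from $p_{ij}$ to $q_{ij}$ has its second vertex in the free slot of $S_i$, and its penultimate vertex in the free slot of $S_j'$. These $2r^2$ vertices fill all the free slots, so $R_{ij}$ has no other vertex in any track $X$ or $Y$.

Suppose that the second and penultimate vertices of $R_{ij}$ are not consecutive. Then its third vertex is in $K_1$, in a track $U$ or $V$ of a primed selector. The path continues downwards, so the vertex before its penultimate vertex is also in such a track. But there is no edge from such a track to a slot of a primed selector, a contradiction. So for all $i,j$ there is an edge from slot $C_{a_i}$ of $S_i$ to slot $C_{b_j}$ of $S_j'$. It follows that $a_i=b_i$ for all $i$, and that $\{a_1,\ldots,a_r\}$ is a clique of size $r$. This proves \ref{hard}.\bbox

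\end{document}
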